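# Nonlinear lower bounds for the Dirichlet fractional Laplacian and global regularity for critical SQG in Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Constantin–Ignatova nonlinear lower bound on every open subset of $\mathbb R^n$, with no boundary cutoff and with a constant independent of the set and the dimension. We then prove a second lower bound, adapted to the boundary, and apply it to the critical surface quasi-geostrophic equation in an arbitrary bounded Lipschitz planar domain. Every $L^2$ datum generates a global solution that is, for positive times, smooth in the interior and Hölder continuous up to the boundary. For Lipschitz data vanishing on the boundary, and for a range of Hölder data, the solution is unique in the Leray–Hopf class. Re-entrant corners, where the velocity can be unbounded, are allowed.

## 1. Introduction

For an open set $\Omega$, let $\Delta$ be the Dirichlet Laplacian, $\Lambda=(-\Delta)^{1/2}$ and $d(x)=\operatorname{dist}(x,\partial\Omega)$. Let $S_t=e^{t\Delta}$, with kernel $p_t(x,y)$, and let $g_t$ be the Gauss kernel. In a planar domain the critical SQG equation is

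$$\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0,\qquad u=\nabla^\perp\Lambda^{-1}\theta. \tag{SQG}$$

### Known results

Constantin and Ignatova [CI1] extended the nonlinear lower bound of Constantin and Vicol [CV] to bounded smooth domains. For $f=\partial q$ they proved

$$D_\alpha(f):=f\Lambda^{2\alpha}f-\tfrac12\Lambda^{2\alpha}f^2\ge c(\Omega,\alpha)\,\|q\|_\infty^{-2\alpha}|f|^{2+2\alpha}$$

at points where $|f|\ge C\|q\|_\infty/d$. In smooth domains the remaining points are covered by their later bound $D_\alpha(f)\ge c(\Omega,\alpha)f^2d^{-2\alpha}$ [CI2]. See [Ca] for a recent short proof on the torus when $\alpha=1/2$.

The paper [CI1] also constructed global weak solutions of (SQG) in smooth domains. The main later results are these.

- Interior Lipschitz regularity was proved in [CI2, Ig], and conditional boundary estimates in [CI3].
- Stokols and Vasseur [SV] obtained Hölder continuity up to the boundary for $L^2$ data in $C^{2,\beta}$ domains, with an exponent depending on the size of the data.
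- Constantin, Ignatova and Q.-H. Nguyen [CIN] proved global existence and uniqueness of regular solutions in smooth domains, for Hölder data vanishing on the boundary.
- Abdo and Lin [AL] used [SV, CIN] to treat the forced equation with $H^1_0$ data.

I know of no large-data regularity or uniqueness theorem for general $C^1$, convex or polygonal domains.

### New results

For $f\in L^\infty(\Omega)$ we interpret $D_\alpha(f)$ through the heat semigroup, as in [CI1]:

$$D_\alpha(f)=\frac{\alpha}{2\Gamma(1-\alpha)}\int_0^\infty\big(f^2-2fS_tf+S_t(f^2)\big)\frac{dt}{t^{1+\alpha}}\in[0,\infty].$$

**Theorem 1.** *Let $\Omega\subset\mathbb R^n$ be any open set, $0<\alpha<1$, and $e$ a unit vector. If $q\not\equiv0$ and $f=\partial_eq$ belong to $L^\infty(\Omega)$, then throughout $\Omega$*

$$D_\alpha(f)\ge\frac{|f|^{2+2\alpha}}{8\,\Gamma(1-\alpha)\,(3\|q\|_\infty)^{2\alpha}}.$$

Now let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain. Call $L>0$ *admissible* if, near each boundary point and in suitable orthonormal coordinates, $\Omega$ is the region above a Lipschitz graph that is either convex or $L$-Lipschitz. Set

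$$\kappa_\Omega=\sup_{L\text{ admissible}}\frac{\pi}{\pi+2\arctan L}\in(\tfrac12,1].$$

Thus $\kappa_\Omega=1$ for convex domains and for $C^1$ domains. For a polygon with largest angle $\vartheta>\pi$, we have $\kappa_\Omega=\pi/\vartheta$.

Write $Q(f,g)=\langle\Lambda^{1/2}f,\Lambda^{1/2}g\rangle$. A *Leray–Hopf solution* with datum $\theta_0$ is a function $\theta\in C_w([0,\infty);L^2)\cap L^2(0,\infty;D(\Lambda^{1/2}))$ with $\theta(0)=\theta_0$ such that

$$\iint\theta(\partial_t\phi+u\cdot\nabla\phi)=\int Q(\theta,\phi)\,dt,\qquad \|\theta(t)\|_2^2+2\int_0^tQ(\theta,\theta)\le\|\theta_0\|_2^2$$

for all $\phi\in C^1_c(\Omega\times(0,\infty))$ and all $t>0$.

**Theorem 2.** *Let $\Omega\subset\mathbb R^2$ be any bounded Lipschitz domain.*

*(a) For every $\theta_0\in L^2(\Omega)$ there is a Leray–Hopf solution $\theta\in C^1(\Omega\times(0,\infty))$ that is $C^\infty$ in $x$ and satisfies (SQG) pointwise. For $0<\sigma<\kappa_\Omega$ and $t\ge\tau>0$,*

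$$|\theta|\le Cd^{\sigma},\qquad|\nabla\theta|\le Cd^{2\sigma-2},\qquad\|\theta(t)\|_{C^{\sigma/(2-\sigma)}(\overline\Omega)}\le C, \tag{1.1}$$

*where $C=C(\Omega,\sigma,\tau,\|\theta_0\|_2)$. In particular $\theta(t)\in C^{1/3}(\overline\Omega)$ for $t>0$.*

*(b) Suppose $\theta_0\in C^{0,a}(\overline\Omega)$ vanishes on $\partial\Omega$, where $\kappa_\Omega^{-1}-1<a\le1$. Then $\theta$ is the only Leray–Hopf solution with datum $\theta_0$. More generally, every Leray–Hopf solution $\tilde\theta$ satisfies*

$$\sup_{t\le T}\|\tilde\theta(t)-\theta(t)\|_2\le C(\Omega,\theta_0,T)\,\|\tilde\theta(0)-\theta_0\|_2.$$

Part (b) covers Lipschitz data in every Lipschitz domain, and all Hölder exponents in convex or $C^1$ domains.

If $w_1$ is the first eigenfunction, then $e^{-t\sqrt{\lambda_1}}w_1$ solves (SQG). At a re-entrant corner of angle $\vartheta$ it behaves like $r^{\pi/\vartheta}$. Hence, on nonconvex polygons, the first bound in (1.1) fails for $\sigma>\kappa_\Omega$, and $u$ and $\nabla\theta$ can be unbounded. The higher regularity up to the boundary proved in [CIN] for smooth domains therefore does not extend to Lipschitz domains. We do not claim that the other exponents are optimal.

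### Method

Near a re-entrant corner the drift is stronger than the dissipation by scaling. The main observation is that its singular part is tangent to the level curves of a fixed function $H=\Lambda^{-1}(d^\beta)$. We deduce this from the boundary Harnack principle and the monotonicity argument of Alt, Caffarelli and Friedman [ACF]. Powers of $H$ then serve as barriers.

Several other ideas come from earlier work. Touching-point arguments for SQG go back to [KNV, Ki]. Absorbing the velocity into the dissipation by means of a small exponent comes from [CV, CTV]. The use of $\Lambda1\ge c/d$ and of interior comparison with the whole plane comes from [CI2].

## 2. Proof of Theorem 1

By homogeneity assume $\|q\|_\infty=1$. Fix $x$ with $f(x)\ne0$, and a smooth bounded open set $U\Subset\Omega$ containing $x$. Write the heat kernel of $U$ as $p^U_t(x,y)=g\,m$, where $g=g_t(x-y)$. Then $0\le m\le1$, $m=0$ for $y\in\partial U$, and

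$$g\,\partial_tm=g\Delta m+2\nabla g\cdot\nabla m.$$

This gives a weighted energy identity in the spirit of [Gr]:

$$(\partial_t-\Delta)(gm^2)=-2g|\nabla m|^2.$$

The function $gm^2$ vanishes to second order on $\partial U$, and $\int_Ugm^2\le1$. Therefore $\rho(t)=(\int_Ug|\nabla m|^2dy)^{1/2}$ satisfies $\int_0^\infty\rho^2dt\le\frac12$. Integration by parts and Cauchy–Schwarz give

$$|S^U_tf(x)|\le\int_U\big(m|\partial_eg|+g|\partial_em|\big)\,dy\le(\pi t)^{-1/2}+\rho(t).$$

Let $\|\cdot\|_*$ be the norm of $L^2((\tau,\infty),t^{-1-\alpha}dt)$. Exhausting $\Omega$ by such sets $U$ and using Fatou's lemma, we get

$$\|S_tf(x)\|_*\le(\pi^{-1/2}+2^{-1/2})\,\tau^{-(1+\alpha)/2}\le\tfrac32\alpha^{-1/2}\tau^{-(1+\alpha)/2}.$$

The constant $f(x)$ has norm $\alpha^{-1/2}\tau^{-\alpha/2}|f(x)|$. The choice $\sqrt\tau=3/|f(x)|$ thus yields

$$\|f(x)-S_tf(x)\|_*^2\ge\frac{f(x)^2}{4\alpha\tau^\alpha}.$$

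Since $(S_tf)^2\le S_t(f^2)$, we have $D_\alpha(f)(x)\ge\frac{\alpha}{2\Gamma(1-\alpha)}\|f(x)-S_tf(x)\|_*^2$. The theorem follows. ∎

## 3. Preliminaries for Theorem 2

### Approximating domains

By scaling assume $\operatorname{diam}\Omega\le1$. Fix $\kappa\in(0,\kappa_\Omega)$. Choose an admissible $L$ such that $\omega=\pi-2\arctan L$ satisfies $\kappa(2\pi-\omega)<\pi$.

Extend $d$ by zero and mollify it at scale $1/n$. Let $\Omega_n$ be the superlevel set of the resulting function at a regular value in $(2/n,3/n)$. Then $\Omega_n$ is smooth and $\{d>4/n\}\subset\Omega_n\subset\{d>1/n\}$.

In a chart where $\partial\Omega$ is an $L'$-Lipschitz graph, $d$ and its mollification are nondecreasing in all directions $e$ with $e_2\ge L'|e_1|$. So $\partial\Omega_n$ is also an $L'$-Lipschitz graph there. In a convex chart $d$ is concave in $\Omega$, so $\Omega_n$ is locally convex.

Hence, for large $n$, the domains $\Omega_n$ have uniform Lipschitz character. Each of their boundary points is the vertex of an exterior sector of opening $\omega$ and fixed radius $r_0$.

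**Until the end of Section 6, $\Omega$ denotes one of the smooth domains $\Omega_n$.** Unless stated otherwise, constants are independent of $n$ and of the parameter $\eta$ introduced below.

### Heat kernel estimates

We use the standard bounds $0\le p_t(x,y)\le g_t(x-y)$ and $|t\partial_tp_t(x,y)|\le Cg_{Ct}(x-y)$, valid on any open set [Ou, Ch. 6]. Together with $\operatorname{diam}\Omega\le1$ they give

$$|S_tf|+t|\Delta S_tf|\le C(d+\sqrt t)^\beta e^{-ct}\qquad\text{if }|f|\le d^\beta,\quad0\le\beta<1. \tag{3.1}$$

We also have

$$S_t1\le C(d/\sqrt t)^\kappa e^{-ct}. \tag{3.2}$$

To prove this, take polar coordinates $(r,\varphi)$ at $z\in\partial\Omega$, with the exterior sector centred on $\varphi=\pi$. The harmonic function $r^\kappa\cos\kappa\varphi$ is comparable to $r^\kappa$ in $\Omega\cap B(z,r_0)$. For $\sqrt t\le r_0$ and $C_1\gg C_2\gg1$, the maximum principle and (3.1) give

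$$S_t1\le C_1t^{-\kappa/2}r^\kappa\cos\kappa\varphi-C_2r^2/t\qquad\text{in }\Omega\cap B(z,\sqrt t).$$

This proves (3.2) for $t\le r_0^2$. The semigroup property gives the rest.

For $f$ bounded on $\Omega$ and $C^{1,\gamma}$ near $x$, set

$$\Lambda f(x)=\frac1{2\sqrt\pi}\int_0^\infty\big(f(x)-S_tf(x)\big)t^{-3/2}dt. \tag{3.3}$$

This is continuous near $x$, and agrees with the spectral definition if $f\in H^1_0$. Let $K(x,y)=\frac1{2\sqrt\pi}\int_0^\infty p_t(x,y)t^{-3/2}dt$. Then

$$\Lambda1\ge c/d,\qquad K(x,y)\ge c|x-y|^{-3}\quad\text{for }|x-y|\le\tfrac34d(x). \tag{3.4}$$

The first bound follows from (3.2). The second follows by comparison with the heat kernel of $B(x,\frac43|x-y|)$ and scaling.

For $\eta\ge0$ define

$$I_\eta=\pi^{-1/2}\int_\eta^\infty S_t\,\frac{dt}{\sqrt t},\qquad k_\eta=\pi^{-1/2}\int_\eta^\infty\nabla g_t\,\frac{dt}{\sqrt t},\qquad R_\eta f=k_\eta*f.$$

Thus $I_0=\Lambda^{-1}$. The kernel $k_\eta$ is odd and satisfies $|\nabla^jk_\eta(y)|\le C_j|y|^{-2-j}$.

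Let $\Lambda_0$ be the half-Laplacian on $\mathbb R^2$. For $\zeta\in C_c^\infty$ and $0<\gamma<1$, the order-zero operators $R_\eta$ and $[\Lambda_0,\zeta]$ are bounded in $C^{k,\gamma}$ on functions supported in a fixed ball.

Given $x\in\Omega$, we always write $\delta=d(x)$. We let $\chi$ be a standard radial cutoff equal to $1$ on $B(x,\delta/2)$ and supported in $B(x,3\delta/4)$.

**Lemma 3.** *Let $f\in C^{1,\gamma}_{loc}$ satisfy $|f|\le d^\beta$, with $0\le\beta<1$. On $B(x,\delta/4)$,*

$$\Lambda f=\Lambda_0(\chi f)+F,\qquad\nabla I_\eta f=R_\eta(\chi f)+W,$$

*where $|\nabla^kF|\le C\delta^{\beta-1-k}$ and $|\nabla^kW|\le C\delta^{\kappa-1-k}$ for each $k\ge0$. For the second formula, local Hölder continuity of $f$ suffices.*

*Proof.* The function $E(t)=S_tf-g_t*(\chi f)$, extended by zero to $t\le0$, solves the heat equation in $B(x,\delta/2)\times\mathbb R$. Interior estimates for $\nabla^kE$ and $\partial_t\nabla^kE$ give, on $B(x,\delta/4)$,

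$$|\nabla^kE(t)|\le C\delta^{-k}\min(1,t/\delta^2)\sup_{B(x,\delta/2)\times(t-\delta^2/2,\,t]}|E|. \tag{3.5}$$

By (3.1) the supremum is at most $C(\delta+\sqrt t)^\beta$. For $t\ge\delta^2$, by (3.2), it is also at most $C(\delta/\sqrt t)^\kappa e^{-ct}+C\delta^2/t$. Insert these bounds in

$$F=-\frac1{2\sqrt\pi}\int_0^\infty E\,t^{-3/2}dt,\qquad W=\pi^{-1/2}\int_\eta^\infty\nabla E\,t^{-1/2}dt.\qquad∎$$

## 4. A cancellation at the boundary

We use the boundary Harnack principle (see [JK1]) in the following form. There are $C_0,r_*>0$, depending only on the Lipschitz character, with this property. If $z\in\partial\Omega$, $r\le r_*$, and $h_1,h_2\ge0$ are harmonic in $\Omega\cap B(z,r)$ and vanish continuously on $\partial\Omega\cap B(z,r)$, then

$$h_1(x)h_2(y)\le C_0h_1(y)h_2(x)\qquad\text{for }x,y\in\Omega\cap B(z,r/C_0).$$

Fix a small $r_1\le\min(r_*,r_0/2)$, and a Green function $G$ whose pole is at distance at least $3r_1$ from $\partial\Omega$. Put $\xi=\nabla G/G$ where $d<r_1$, and $\xi=0$ elsewhere. Then $|\xi|\le2/d$. Define

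$$\mathcal Dv=\nabla v-\xi v,\qquad\epsilon=\omega/(4\pi).$$

**Lemma 4.** *Let $\delta=d(x)\le\rho\le1$. Let $v\in C^2(\Omega\cap B(x,\rho))$ vanish continuously on $\partial\Omega\cap B(x,\rho)$. Then*

$$|\mathcal Dv(x)|\le C(\delta/\rho)^\epsilon\big(\rho^{-1}\sup|v|+\rho\sup|\Delta v|\big).$$

*Proof.* When $\rho/\delta$ is bounded, this follows from the interior gradient estimate. Shrinking $\rho$ by a bounded factor, we may therefore assume that $\rho\le r_1$ and that $\rho/\delta$ is large. Let $z$ be a boundary point nearest to $x$.

*Step 1: $v$ is harmonic and $|v|\le1$.* Let $h$ be harmonic in $\Omega\cap B(z,\rho/2)$ with boundary values $|v|$, so that $|v|\le h\le1$. The boundary Harnack principle for $h$ and $G$ shows that

$$w=v-\frac{v(x)}{G(x)}G$$

satisfies $|w|\le1+C_0$ in $\Omega\cap B(x,\rho')$, where $\rho'=\rho/(4C_0)$. Moreover $w(x)=0$ and $\nabla w(x)=\mathcal Dv(x)$. We may assume that this vector is nonzero.

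Extend $w$ by zero outside $\Omega$. Its positive and negative parts $w_\pm$ are subharmonic and locally Lipschitz in $B(x,\rho')$. By the maximum principle, $w$ takes both signs on each circle $\partial B(x,r)$ with $r<\rho'$.

Let $\vartheta_\pm(r)$ be the angular measure of $\{w_\pm>0\}$ on this circle, and put $J_\pm(r)=\int_{B(x,r)}|\nabla w_\pm|^2$. Integration by parts and Wirtinger's inequality on each arc give, for a.e. $r$,

$$J_\pm=\int_{\partial B(x,r)}w_\pm\partial_rw_\pm\le\frac{r\vartheta_\pm}{\pi}\|\partial_{\rm tan}w_\pm\|_{L^2(\partial B)}\|\partial_rw_\pm\|_{L^2(\partial B)}\le\frac{r\vartheta_\pm}{2\pi}J_\pm'.$$

Hence

$$r\,(\log J_+J_-)'\ge\frac{8\pi}{\vartheta_++\vartheta_-}\ge4.$$

For $r\ge C\delta$, the circle meets the exterior sector at $z$ in an arc of angle at least $\omega/2$. In that range the lower bound improves to $4+4\epsilon$.

As $r\to0$, we have $r^{-4}J_+J_-\to\frac{\pi^2}4|\nabla w(x)|^4$. Caccioppoli's inequality gives $J_\pm(\rho'/2)\le C$. Integrating the differential inequality yields $|\nabla w(x)|^4\le C(\delta/\rho)^{4\epsilon}\rho^{-4}$, as required.

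*Step 2: general $v$.* Put $N=\sup|\Delta v|$ and $\rho_j=2^{-j}\rho$, and choose $m$ with $\delta\le\rho_m<2\delta$. Let $h_j$ be harmonic in $\Omega\cap B(x,\rho_j)$ with boundary values $v$. By the maximum principle, $|v-h_j|\le N\rho_j^2$ there. Write

$$v=h_1+\sum_{j=1}^{m-1}(h_{j+1}-h_j)+(v-h_m).$$

Apply Step 1 to the harmonic terms and the interior gradient estimate to the last term:

$$|\mathcal Dv(x)|\le C(\delta/\rho)^\epsilon\rho^{-1}\sup|v|+CN\sum_j(\delta/\rho_j)^\epsilon\rho_j+CN\delta.$$

Since $\epsilon<1$, the last two terms are at most $CN(\delta/\rho)^\epsilon\rho$. ∎

**Lemma 5.** *Let $0\le\beta\le\epsilon/2$, and let $f$ be locally Hölder with $|f|\le d^\beta$. Then*

$$|\mathcal DI_\eta f(x)-R_\eta(\chi f)(x)|\le C\delta^\beta.$$

*Proof.* For $t\le\delta^2$, (3.1) and (3.5) give

$$|\mathcal DS_tf(x)-\nabla g_t*(\chi f)(x)|=|\nabla E-\xi S_tf|(x)\le C\delta^{\beta-1}.$$

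For $t\ge\delta^2$, Lemma 4 with $\rho=\min(\sqrt t,1)$, together with (3.1), gives

$$|\mathcal DS_tf(x)|\le C\delta^\epsilon t^{(\beta-\epsilon-1)/2}.$$

Also $|\nabla g_t*(\chi f)|\le C\delta^{2+\beta}t^{-3/2}$. Integrate these bounds against $t^{-1/2}dt$. ∎

For $0\le\beta\le\epsilon/2$ set $H=H_\beta=\Lambda^{-1}(d^\beta)$. By Lemma 3, $H\in C^{1,1/2}_{loc}$. We claim that

$$cd^{1+\beta}\le H\le Cd^\kappa,\qquad|\mathcal DH|\le Cd^\beta,\qquad|\nabla H|\le CH/d. \tag{4.1}$$

Comparison with $B(x,\delta/2)$ gives $S_t(d^\beta)(x)\ge c\delta^\beta$ for $t\le\delta^2$, which proves the lower bound. The upper bound follows from (3.2).

Since $k_0$ is odd and $\chi d^\beta$ has Lipschitz constant at most $C\delta^{\beta-1}$, we have $|R_0(\chi d^\beta)(x)|\le C\delta^\beta$. Lemma 5 then bounds $\mathcal DH$. Finally, $|\nabla H|\le Cd^\beta+2H/d\le CH/d$.

We can now prove the boundary lower bound.

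**Proposition 6.** *There is $c_1>0$ with the following property. Let $0\le\beta\le\epsilon/2$ and $0<\alpha<1$. Let $\theta\in C^{1,1/2}_{loc}(\Omega)$ satisfy $|\theta|\le Ad^\beta$, and put $u=\nabla^\perp I_\eta\theta$. Suppose that $\theta(x)>0$, that $\alpha A\delta^\beta\le c_1(1-\alpha)$, and that*

$$\theta\le\Phi:=\theta(x)\Big(1-\alpha+\alpha\frac H{H(x)}\Big)\quad\text{in }\Omega.$$

*Then*

$$\Lambda\theta(x)-|u\cdot\nabla\theta(x)|\ge c_1(1-\alpha)\,\theta(x)/\delta.$$

*Proof.* Put

$$\mathcal E=\int_{B(x,3\delta/4)}\frac{(\Phi-\theta)(y)}{|x-y|^3}\,dy\ge0.$$

We have $\Phi(x)=\theta(x)$ and $\Lambda H\ge0$. So (3.4) gives

$$\Lambda\theta(x)=\Lambda\Phi(x)+\int_\Omega K(x,y)(\Phi-\theta)(y)\,dy\ge c(1-\alpha)\frac{\theta(x)}\delta+c\,\mathcal E. \tag{4.2}$$

By the last bound in (4.1), $\chi\Phi$ has Lipschitz constant at most $C\theta(x)/\delta$. Therefore

$$|R_\eta(\chi\theta)(x)|\le|R_\eta(\chi\Phi)(x)|+|R_\eta(\chi(\Phi-\theta))(x)|\le C\theta(x)+C\delta\mathcal E.$$

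Let $\psi=I_\eta\theta$, so that $|\psi|\le AH$. By Lemma 5 and (4.1), at the point $x$,

$$\Big|\nabla\psi-\frac\psi H\nabla H\Big|=\Big|\mathcal D\psi-\frac\psi H\mathcal DH\Big|\le CA\delta^\beta+C\delta\mathcal E.$$

Since $\Phi$ touches $\theta$ at $x$, we have $\nabla\theta=\alpha\theta\nabla H/H$ there. The multiple of $\nabla H$ subtracted above thus contributes nothing to $\nabla^\perp\psi\cdot\nabla\theta$. Using $\theta(x)\le A\delta^\beta$, we find

$$|u\cdot\nabla\theta(x)|\le C\alpha\frac{\theta(x)}\delta\big(A\delta^\beta+\delta\mathcal E\big)\le C\alpha A\delta^\beta\Big(\frac{\theta(x)}\delta+\mathcal E\Big).$$

For small $c_1$ this is at most half the right side of (4.2). ∎

## 5. Hölder estimates

### The regularized equation

For $\eta>0$ and $\theta_0\in C_c^\infty(\Omega)$, consider

$$\partial_t\theta+u\cdot\nabla\theta+\Lambda\theta=0,\qquad u=\nabla^\perp I_\eta\theta. \tag{5.1}$$

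Here $\|u\|_{C^2(\overline\Omega)}\le C_{\eta,n}\|\theta\|_2$. We use Galerkin approximations $\theta_m$ in the eigenfunction basis, as in [CI1]. They satisfy the $L^2$ energy identity. Both $u_m\cdot\nabla\theta_m$ and $\Delta\theta_m$ vanish on $\partial\Omega$, and $\operatorname{div}u_m=0$. Hence

$$\tfrac12\tfrac d{dt}\|\Delta\theta_m\|_2^2+\|\Lambda^{5/2}\theta_m\|_2^2=-\int\Delta(u_m\cdot\nabla\theta_m)\Delta\theta_m\le C_{\eta,n}\|\theta_0\|_2\|\Delta\theta_m\|_2^2.$$

By compactness, (5.1) has a global solution that satisfies the energy identity and, for every $T$,

$$\theta\in L^\infty(0,T;H^2\cap H^1_0)\cap L^2(0,T;H^{5/2}).$$

By Sobolev embedding, $\theta\in L^2_tC^{1,1/2}(\overline\Omega)$ and $\partial_t\theta\in L^2_tC(\overline\Omega)$. This regularity is used only qualitatively.

We use the following standard fact. If $X$ is compact and $Z\in W^{1,1}_tC(X)$, then $\mu(t)=\max_XZ(t)$ is absolutely continuous. For a.e. $t$, we have $\mu'=\partial_tZ$ at every maximum point.

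At a positive maximum $\mu$ of $\pm\theta$ the gradient vanishes. Formula (3.3) and the bound $\|S_s\theta\|_\infty\le Cs^{-1/2}\|\theta_0\|_2$ then give $\mu'\le-c\mu^2/\|\theta_0\|_2$. Thus

$$\|\theta(t)\|_\infty\le\min\big(\|\theta_0\|_\infty,\ C\|\theta_0\|_2/t\big). \tag{5.2}$$

### Two propagation lemmas

Assume in the next two lemmas that

$$|\theta|\le M\quad\text{and}\quad|\theta|\le Ad^\beta\qquad\text{for }t\ge t_0,$$

where $0\le\beta\le\epsilon/2$. A *$\nu$-gauge* is a Lipschitz function $\ell:[t_0,\infty)\to(0,\nu]$ with $0\le\ell'\le\nu$.

**Lemma 7.** *Let $0<\alpha<1$. If $\beta=0$, assume $\alpha A\le c_1(1-\alpha)$. There is $\nu=\nu(A,\alpha,\beta)>0$ such that, for every $\nu$-gauge, the inequality*

$$|\theta|\le\Psi:=M\big(H_\beta/\ell^{1+\beta}\big)^\alpha$$

*holds for all $t\ge t_0$ if it holds at $t_0$.*

*Proof.* A positive maximum of $\theta-\Psi$ is attained at an interior point $x$. There $\Psi(x)<M$, so (4.1) gives $\delta\le C\ell\le C\nu$. By concavity of $s\mapsto s^\alpha$,

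$$\theta\le\theta(x)+\Psi-\Psi(x)\le\theta(x)+\alpha\Psi(x)\big(H/H(x)-1\big).$$

This is the touching hypothesis of Proposition 6, with $\alpha\Psi(x)/\theta(x)<\alpha$ in place of $\alpha$. The smallness hypothesis holds by assumption if $\beta=0$, and for small $\nu$ if $\beta>0$. Hence, for small $\nu$,

$$\partial_t(\theta-\Psi)(x)\le-c_1(1-\alpha)\frac{\theta(x)}\delta+2\nu\frac{\theta(x)}\ell\le0.$$

So the maximum cannot become positive. The same argument applies to $-\theta$. ∎

**Lemma 8.** *Let $\beta>0$. There are $\gamma_0,\nu>0$, depending on $M,A,\beta$, such that for $0<\gamma\le\gamma_0$ and every $\nu$-gauge, the inequality*

$$|\theta(x)-\theta(y)|\le m(|x-y|):=2M\big(|x-y|/\ell\big)^\gamma\qquad(x,y\in\overline\Omega)$$

*holds for all $t\ge t_0$ if it holds at $t_0$.*

*Proof.* Take $\gamma_0\le\beta/2$. Suppose $Z=\theta(x)-\theta(y)-m(|x-y|)$ has a positive maximum $\mu$ at $(x,y)$. Write $h=x-y$, $r=|h|$, and

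$$\Theta=\theta(x)-\theta(y)=\mu+m(r)\le2M.$$

Then $0<r<\ell$, and $2M(r/\ell)^{\beta/2}\le\Theta\le2A(\delta+r)^\beta$. Thus $r\le(A/M)^{2/\beta}\nu(\delta+r)^2$. For small $\nu$ this forces

$$r\le\delta^2/16.$$

In particular both points are interior. So $\nabla\theta(x)=\nabla\theta(y)$, and this vector has length at most $\gamma\Theta/r$.

Put $q(z)=(\chi\theta)(z)-(\chi\theta)(z-h)$. By maximality, $q\le\Theta=q(x)$ on $B(x,\delta/4)$, and $q\le\Theta+CMr/\delta$ on $\mathbb R^2$. Define

$$\mathcal E=\int_{B(x,\delta/4)}\frac{\Theta-q(z)}{|x-z|^3}\,dz.$$

Lemma 3, applied with exponent $0$, and the singular integral formula for $\Lambda_0$ give

$$\Lambda\theta(x)-\Lambda\theta(y)\ge\Lambda_0q(x)-CMr/\delta^2\ge\frac{\mathcal E}{2\pi}-CM.$$

For $z\in B(x,r)$, maximality also gives

$$q(z)+q(z-h)=\theta(z)-\theta(z-2h)\le\mu+2^\gamma m(r)\le\tfrac32\Theta.$$

Integrating in $z$ shows that $\int_{B(x,2r)}(\Theta-q)\ge cr^2\Theta$. Hence $\mathcal E\ge c\Theta/r$.

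Split $k_\eta=k'+k''$ with a smooth radial cutoff, so that $k'$ is supported in $B(0,2r)$ and $k''$ vanishes on $B(0,r)$. Oddness gives $|k'*q(x)|\le Cr\mathcal E$. Moving the difference onto the kernel gives $|k''*q(x)|\le Mr\|\nabla k''\|_1\le CM$. By Lemma 3 and $r\le\delta^2$,

$$|u(x)-u(y)|\le C(r\mathcal E+M).$$

Altogether,

$$\partial_tZ\le-\frac{\mathcal E}{2\pi}+CM+C\gamma\frac\Theta r(r\mathcal E+M)+\frac{\nu\Theta}\ell.$$

Since $\Theta\ge2Mr/\ell$, we have $M\le\nu\Theta/r$. Also $\Theta/\ell\le\Theta/r\le C\mathcal E$. Therefore

$$\partial_tZ\le\big(-\tfrac1{2\pi}+C\nu+C\gamma M\big)\mathcal E\le0$$

when $\nu$ and $\gamma_0$ are small. ∎

**Proposition 9.** *There are $A,\gamma>0$ such that*

$$|\theta|\le Ad^\sigma,\qquad\|\theta(t)\|_{C^\gamma(\overline\Omega)}\le A\qquad(t\ge t_0) \tag{5.3}$$

*in each of the following cases.*

1. *$t_0>0$ and $0<\sigma<\kappa$. The constants depend on $t_0$, $\sigma$ and a bound for $\|\theta_0\|_2$.*
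2. *$t_0=0$ and $0<\sigma<\kappa a$, where $0<a\le1$. The constants depend on $a$, $\sigma$ and a bound for $\|\theta_0\|_{C^{0,a}}$.*

*Proof.* *Case 2.* Let $M\ge\|\theta_0\|_{C^{0,a}}$. Suppose $(1+\beta)\alpha\le a$ and $\gamma\le a$. By (4.1), the inequalities of Lemmas 7 and 8 hold at time zero with a small constant gauge of uniform size. We proceed in two stages.

First apply Lemma 7 with $\beta=0$, $A=M$ and $\alpha$ small. By (4.1), this gives $|\theta|\le Cd^\beta$ for all sufficiently small $\beta>0$.

Next take $\alpha=\sigma/\kappa<a$, and choose such a $\beta$ with $(1+\beta)\alpha<a$. Lemma 7 gives the first bound in (5.3), and Lemma 8 gives the second.

*Case 1.* By (5.2), $|\theta|\le M$ for $t\ge t_0/3$. Run the same two stages with $a=1$, starting at $t_1=t_0/3$ and $t_1=2t_0/3$ respectively. Use the gauges

$$\ell(t)=\min\big(\nu,\ \ell_0+\nu(t-t_1)\big).$$

The function $\theta(t_1)\in H^2\cap H^1_0$ is Hölder continuous of every order less than one. So the required inequalities hold at $t_1$ for some $\ell_0>0$. For $t\ge t_1+t_0/3$ we have $\ell\ge\nu\min(1,t_0/3)$, so the resulting bounds do not depend on $\ell_0$. ∎

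## 6. Gradient estimates

We need a linear estimate with explicit dependence on the size of the drift. As in [Si], we work in a frame moving with the flow.

**Lemma 10.** *Let $0<\gamma<1$ and $\lambda\ge1$. Let $v\in L^2(0,T;C^1(\mathbb R^2))$ be continuous, supported in a fixed ball, and satisfy*

$$\partial_tv+b\cdot\nabla v+\Lambda_0v=f.$$

*Suppose that, at all times,*

$$\|v\|_{C^\gamma}\le A,\qquad\|f\|_{C^\gamma}+\|b\|_\infty\le A\lambda,\qquad|b(x)-b(y)|\le A\big(|x-y|^\gamma+\lambda|x-y|\big).$$

*Then $\|\nabla v(t)\|_\infty\le C(A,\gamma)(\lambda+t^{\gamma-1})$. Moreover $\|v(t)\|_{C^{1,\gamma}}\le C(A,\gamma,\lambda,\tau)$ for $t\ge\tau>0$.*

*Proof.* Put $N(s)=\|\nabla v(s)\|_\infty$. Fix $(x,t)$, and choose a solution of $X'=b(X,s)$ with $X(t)=x$. Then $V(y,s)=v(X(s)+y,s)$ solves $\partial_sV+\Lambda_0V=h$, where

$$h=f(X+y)-\big(b(X+y)-b(X)\big)\cdot\nabla V.$$

Consequently

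$$|h(y,s)-h(0,s)|\le A\lambda|y|^\gamma+A\big(|y|^\gamma+\lambda|y|\big)N(s).$$

The Poisson kernel $P_s$ satisfies $\int\nabla^jP_s=0$ and $\int|\nabla^jP_s||y|^pdy\le Cs^{p-j}$ for $j=1,2$ and $0\le p\le1$. Differentiate Duhamel's formula, started at time $t_1$, at $y=0$. For $0<t-t_1\le1/\lambda$ we obtain

$$N(t)\le C(t-t_1)^{\gamma-1}+C\lambda^\gamma\int_{t_1}^t(t-s)^{\gamma-1}N(s)\,ds.$$

The singular Gronwall lemma [He, §7.1], in the variable $\lambda t$, gives $N(t)\le C(t-t_1)^{\gamma-1}$. Taking $t_1=\max(0,t-1/\lambda)$ proves the first claim.

For $t\ge\tau$ we now have $|h(y,s)-h(0,s)|\le C|y|^\gamma$ on $[t-\tau/2,t]$. Duhamel's formula on this interval gives, for $0<\varrho\le1$,

$$|\nabla^2P_\varrho*v(x,t)|\le C+C\int_0^\infty(\varrho+s)^{\gamma-2}ds\le C\varrho^{\gamma-1}.$$

This is the Poisson-integral characterization of $C^{1,\gamma}$ [St, Ch. V, §4]. ∎

**Proposition 11.** *In either case of Proposition 9, after decreasing $\gamma>0$,*

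$$|\nabla\theta(x,t)|\le C\big(d(x)^{\sigma+\kappa-2}+(t-t_0)^{\gamma-1}\big)\qquad(t>t_0). \tag{6.1}$$

*All spatial derivatives of $\theta$ are bounded, uniformly in $n$ and $\eta$, on $\{d\ge\tau,\ t\ge t_0+\tau\}$ for each $\tau>0$.*

*Proof.* Apply (5.3) with an exponent slightly larger than $\sigma$, and interpolate between its two bounds. For some smaller $\gamma\in(0,\sigma]$ this gives

$$\|\theta(t)\|_{C^\gamma(B(x,3\delta/4))}\le C\delta^\sigma.$$

Rescale space and time by $\delta$ about $(x,t_0)$, and put $\lambda=\delta^{\kappa-1}\ge1$. By Lemma 3, on the rescaled ball $B_{1/4}$,

$$\partial_t\theta+u\cdot\nabla\theta+\Lambda_0(\chi\theta)=-\delta F,\qquad u=\big(R_\eta(\chi\theta)+W\big)^\perp.$$

In the rescaled variables,

$$\|\chi\theta\|_{C^\gamma}+\|\delta F\|_{C^1}\le C\delta^\sigma,\qquad\|W\|_{C^1}\le C\lambda.$$

Choose $\chi_1\in C_c^\infty(B_{1/8})$ equal to $1$ near $0$, and $\chi_2\in C_c^\infty(B_{1/4})$ equal to $1$ on $B_{1/8}$. Then $v=\chi_1\theta$ solves the equation of Lemma 10 on $\mathbb R^2$, with

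$$b=\chi_2u,\qquad f=\theta\,u\cdot\nabla\chi_1+[\Lambda_0,\chi_1](\chi\theta)-\chi_1\delta F.$$

The hypotheses of that lemma hold for $\delta^{-\sigma}v$, $\delta^{-\sigma}f$ and $b$, with a uniform $A$. In the original variables, its conclusion reads

$$|\nabla\theta(x,t)|\le C\delta^{\sigma-1}\Big(\delta^{\kappa-1}+\big((t-t_0)/\delta\big)^{\gamma-1}\Big).$$

This implies (6.1), because $\gamma\le\sigma$. The lemma also gives interior $C^{1,\gamma}$ bounds.

Suppose interior $C^{k,\gamma}$ bounds are known for some $k\ge1$. By Lemma 3, the functions $v,b,f$ are then bounded in $C^{k,\gamma}$ away from the initial time. A $k$-fold difference quotient of $v$ solves an equation of the same form, with solution and forcing bounded in $C^\gamma$ independently of the increments. Lemma 10 gives interior $C^{k+1,\gamma}$ bounds, and we conclude by induction. ∎

## 7. Proof of Theorem 2(a)

We return to the original Lipschitz domain $\Omega$. Choose $\theta_{0,n}\in C_c^\infty(\Omega_n)$ converging to $\theta_0$ in $L^2$. If $\theta_0\in C^{0,a}$ vanishes on $\partial\Omega$, choose them bounded in $C^{0,a}$. This is done by mollifying $\operatorname{sgn}(\theta_0)(|\theta_0|-s)_+$ and letting $s\downarrow0$.

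Let $\theta_n$ solve (5.1) in $\Omega_n$ with $\eta=1/n$, and extend it by zero. For $t\ge\tau>0$ these functions are uniformly Hölder in $x$, by Proposition 9. By Proposition 11 and Lemma 3, all spatial derivatives of $\theta_n$, $u_n$ and $\partial_t\theta_n$ are locally uniformly bounded in $\Omega\times(0,\infty)$.

A subsequence therefore converges to a function $\theta$, uniformly on $\overline\Omega\times[\tau,T]$ and locally with all spatial derivatives.

The heat kernels of $\Omega_n$ converge pointwise to $p_t$ and are dominated by it. The interior bounds and (3.5) give

$$|\theta_n-S_s^{\Omega_n}\theta_n|\le C\min(s,1)$$

locally uniformly in $\Omega\times(0,\infty)$. Dominated convergence in (3.3) and in the definition of $I_\eta$ shows that $\theta$ solves (SQG) pointwise. The terms $u\cdot\nabla\theta$ and $\Lambda\theta$ are continuous, so $\theta\in C^1(\Omega\times(0,\infty))$.

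Next we use the formula

$$Q(f,g)=\frac1{2\sqrt\pi}\int_0^\infty\langle f-S_sf,g\rangle\,s^{-3/2}ds.$$

For $f=g$ the integrand is nonnegative. Fatou's lemma thus gives $\theta\in L^2_tD(\Lambda^{1/2})$ and the energy inequality. Fubini's theorem gives, for a.e. $t$,

$$\int g\,\Lambda\theta=Q(\theta,g)\qquad\text{for compactly supported }g\in D(\Lambda^{1/2}). \tag{7.1}$$

Hence the weak formulation holds.

Since $\|u_n\|_2\le\|\theta_n\|_2$, we have $|\frac d{dt}\langle\theta_n,\phi\rangle|\le C_\phi$ for $\phi\in C_c^\infty(\Omega)$ and large $n$. So $\theta(t)\to\theta_0$ weakly as $t\to0$. The convergence is strong by the energy inequality. Thus $\theta$ is a Leray–Hopf solution.

The bounds (5.3) and (6.1) pass to the limit. The construction does not depend on $\kappa$, so they hold for every $\kappa<\kappa_\Omega$. Taking $\kappa\in(\sigma,\kappa_\Omega)$ and $t_0=\tau/2$ gives the first two bounds in (1.1).

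For the third bound, put $r=|x-y|$. If $r\le\frac12d(x)^{2-\sigma}$, then

$$|\theta(x)-\theta(y)|\le Cr\,d(x)^{2\sigma-2}\le Cr^{\sigma/(2-\sigma)}.$$

Otherwise $|\theta(x)|+|\theta(y)|\le C(d(x)+r)^\sigma\le Cr^{\sigma/(2-\sigma)}$. ∎

## 8. Proof of Theorem 2(b)

Since $\kappa_\Omega(1+a)>1$, we can choose $\kappa<\kappa_\Omega$ and $\sigma<\kappa a$ with $\sigma+\kappa>1$. By (5.3) and (6.1) with $t_0=0$, there are $s\in(0,\frac12)$ and $\gamma>0$ such that

$$\Gamma:=|\nabla\theta|+|\theta|/d\le C\big(d^{-1/2-s}+t^{\gamma-1}\big). \tag{8.1}$$

We use three standard facts about bounded Lipschitz domains, valid for $0<s<\frac12$.

- The Hardy inequalities $\|g/d\|_2\le C\|\nabla g\|_2$ on $H^1_0$ and $\|d^{-s}g\|_2\le C\|g\|_{H^s}$ on $H^s(\Omega)$ hold [Gv, §1.4.4].
- By interpolation, $D(\Lambda^{1-s})=[L^2,H^1_0]_{1-s}=H^{1-s}_0$.
- Every $\psi\in H^1_0$ satisfies $\|\psi\|_{H^{1+s}}\le C\|\Delta\psi\|_{H^{s-1}}$ [JK2, Sa].

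Interpolating the first Hardy inequality gives $\|d^{-1/2}g\|_2\le C\|\Lambda^{1/2}g\|_2$. By the second fact and duality, $\|\Delta\Lambda^{-1}f\|_{H^{s-1}}\le C\|\Lambda^sf\|_2$. Writing $Uf=\nabla^\perp\Lambda^{-1}f$, we deduce that $\|d^{-s}Uf\|_2\le C\|\Lambda^sf\|_2$. With (8.1), this yields

$$\int_\Omega|Uf|\,|g|\,\Gamma\le C\|\Lambda^sf\|_2\|\Lambda^{1/2}g\|_2+Ct^{\gamma-1}\|f\|_2\|g\|_2. \tag{8.2}$$

The right side is integrable on $(0,T)$ when $f,g\in L^\infty_tL^2\cap L^2_tD(\Lambda^{1/2})$.

Choose $\chi_j\in C_c^\infty(\Omega)$ with $0\le\chi_j\le1$, $\chi_j=1$ on $\{d>1/j\}$, and $|\nabla\chi_j|\le C/d$. Multiplication by $\chi_j$ is uniformly bounded on $L^2$ and on $H^1_0$, hence on $D(\Lambda^{1/2})$. By density of $C_c^\infty$, it converges strongly to the identity on $D(\Lambda^{1/2})$.

Let $\tilde\theta$ be a Leray–Hopf solution and put $w=\tilde\theta-\theta$. Test the equation for $\tilde\theta$ with $\chi_j\theta$ on $[\tau,t]$. Using the pointwise equation for $\theta$ and (7.1), we get

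$$\langle\tilde\theta,\chi_j\theta\rangle\Big|_\tau^t=\int_\tau^t\!\!\int_\Omega\tilde\theta\big(U\tilde\theta\cdot\nabla(\chi_j\theta)-\chi_jU\theta\cdot\nabla\theta\big)-\int_\tau^t\big(Q(\tilde\theta,\chi_j\theta)+Q(\chi_j\tilde\theta,\theta)\big).$$

Since $|\nabla(\chi_j\theta)|\le C\Gamma$, estimate (8.2) and dominated convergence allow us to let $j\to\infty$ and then $\tau\to0$. Thus

$$\langle\tilde\theta,\theta\rangle\Big|_0^t+2\int_0^tQ(\tilde\theta,\theta)=\int_0^t\!\!\int_\Omega\tilde\theta\,Uw\cdot\nabla\theta=\int_0^t\!\!\int_\Omega w\,Uw\cdot\nabla\theta.$$

The last equality follows by letting $j\to\infty$ in $\int Uw\cdot\nabla(\chi_j\theta^2)=0$, again using (8.2).

Combine this identity with the two energy inequalities and (8.2):

$$\|w(t)\|_2^2+2\int_0^t\|\Lambda^{1/2}w\|_2^2\le\|w(0)\|_2^2+C\int_0^t\Big(\|\Lambda^sw\|_2\|\Lambda^{1/2}w\|_2+r^{\gamma-1}\|w\|_2^2\Big)dr.$$

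We have $\|\Lambda^sw\|_2\le\|w\|_2^{1-2s}\|\Lambda^{1/2}w\|_2^{2s}$ with $s<\frac12$. Young's inequality therefore gives

$$\|w(t)\|_2^2\le\|w(0)\|_2^2+C\int_0^t(1+r^{\gamma-1})\|w(r)\|_2^2\,dr.$$

By Gronwall's lemma, $\|w(t)\|_2^2\le e^{C(t+t^\gamma)}\|w(0)\|_2^2$. This proves stability and uniqueness. ∎
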